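\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\RR{{\mathbb R}}
\def\cF{{\mathcal F}}
\def\cC{{\mathcal C}}
\def\gr{\operatorname{gr}}
\def\codim{\operatorname{codim}}
\def\eps{\varepsilon}
\def\bangle#1{\langle #1 \rangle}

\begin{document}

\title[The circumradius of convex subcomplexes]
      {The circumradius of convex subcomplexes\\ of spherical buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{51E24, 20E42, 14L24}

\begin{abstract}
We show that a convex subcomplex of a thick spherical building is a
subbuilding or lies in the ball of radius $\pi/2$ around one of its
points. This answers a question of Kleiner and Leeb for subcomplexes
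of every dimension and in all types, including $E_{7}$ and $E_{8}$.
A consequence is a new proof of Tits' Centre Conjecture.
\end{abstract}

\maketitle

\section{Statement of the results}

Let $\Delta$ be a spherical building with its CAT(1) metric.
A subset of $\Delta$ is {\em convex\/} if it contains the segment
between any two of its points at distance less than $\pi$.
Such sets come up in Geometric Invariant Theory, where the one
parameter subgroups destabilizing a given vector form a convex subset
of the building of a reductive group, and Kempf's optimal
subgroup~\cite{Ke} provides a centre for it.

A closed convex subset of a single apartment is a subsphere or lies in
the hemisphere around one of its points.
B.~Kleiner and B.~Leeb~\cite[Question~1.5]{KL2} asked whether this
passes from apartments to the building:
{\em Does every closed convex $\Sigma \subset \Delta$ which is not a
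subbuilding lie in the ball of radius $\pi/2$ around one of its points?}

The classical case is that of subcomplexes. Here the question sharpens
Tits' Centre Conjecture, which only asks for a point of $\Sigma$ fixed
by the automorphisms of $\Delta$ preserving $\Sigma$. For thick
buildings, that conjecture was proved by B.~M\"uhlherr and
J.~Tits~\cite{MT}, B.~Leeb and C.~Ramos-Cuevas~\cite{LR}, and
C.~Ramos-Cuevas~\cite{RC1}. A.~Balser and A.~Lytchak~\cite{BL} found a
fixed point for convex sets of dimension at most two.
These results do not bound the radius. That bound was obtained by
C.~Ramos-Cuevas~\cite{RC2} for subcomplexes in type $A_{n}$, for
top-dimensional subcomplexes in type $D_{n}$, and for the fixed point
set of one type preserving isometry, provided that this set is
top-dimensional or $\Delta$ has no factor of type $F_{4}$ or $E_{n}$.

Our result, proved in Section~\ref{sec6}, covers all subcomplexes:

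\begin{theorem}\label{main}
Let $\Sigma$ be a nonempty convex subcomplex of a thick spherical
building. Then $\Sigma$ is a subbuilding, or there is a point
$b \in \Sigma$ with $d(b,y) \le \pi/2$ for all $y \in \Sigma$.
\end{theorem}

Thickness only serves to exclude factors of type $H_{3}$ and $H_{4}$.
We make no claim on convex subsets that are not subcomplexes.
The proof does not use the Centre Conjecture, and so it yields the
latter anew, in the form of~\cite[Question~1.2]{LR}:

\begin{corollary}\label{centre}
If a convex subcomplex $\Sigma \ne \emptyset$ of a thick spherical
building is not a subbuilding, then some point of $\Sigma$ is fixed by
every isometry of $\Sigma$.
\end{corollary}

We replace $\Sigma$ by its maximal flat pieces. These are polyhedral
cones, and a wall crossing rule governs their facets. A linear program
shows that in a minimal counterexample all facets are positive on a
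face of a Weyl chamber with at least three vertices. This leaves so few
possible facets that they can be discussed by hand.

\section{Background on convex subcomplexes}\label{sec2}

For the geometry of spherical buildings we refer to~\cite[Sec.~3]{KL1}.
We work in the Euclidean cone over $\Delta$, whose apartments are
vector spaces. Any two points lie in an apartment, which defines
$x+y$ and $\bangle{x,y}$.
Let $K$ be the cone over $\Sigma$ and $r := \dim K$.
The cones over simplices are the {\em cells}. Those of dimension $r$
and $r-1$ in $K$ are the {\em top cells\/} and the {\em panels}.
Each function $\bangle{x,\cdot}$ is linear on every cell.

Let $T_{z}$ be the tangent cone of $K$ at $z$, and let
$\gr_{z} \colon K \to T_{z}$ send $y$ to the derivative of
$z + \eps y$ at $\eps = 0$. We use the following standard facts.

\begin{remark}\label{standard}
\begin{enumerate}
\item The map $\gr_{z}$ preserves norms and does not increase
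distances. For $b \in T_{z}$ and $z' = z + \eps b$ with small
$\eps > 0$, we have $\gr_{z'} = \gr_{b} \circ \gr_{z}$ and
$\bangle{z',y} = \bangle{z,y} + \eps \bangle{b, \gr_{z} y}$.
\item A convex subcone isometric to a convex subset of a Euclidean
space lies in an apartment, see~\cite[Prop.~3.9.1]{KL1}.
\item If $x,y \in K$ satisfy $x+y=0$, then
$P(x,y) := \{w \in K; \; \bangle{w,x} + \bangle{w,y} = 0\}$
is a convex subcomplex, and $\gr_{x}$ maps it isometrically
onto $T_{x}$.
\end{enumerate}
\end{remark}

A {\em flat\/} is an $r$-dimensional convex subcomplex of $K$ lying in
an apartment, and a {\em sheet\/} is a maximal flat. Any two cells of
$K$ lie in a common sheet. A {\em mirror\/} in the span of a flat is a
hyperplane whose reflection is induced by an element of the Weyl group
of $\Delta$.

\begin{lemma}\label{extend}
Let $\varrho$ be a panel of a flat $R$.
\begin{enumerate}
\item If $\varrho$ lies in the boundary of $R$, and $e \supset \varrho$
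is a top cell, then $R \cup e$ lies in a sheet. In particular, a panel
in the boundary of a sheet lies in only one top cell.
\item If $\varrho$ lies in three top cells, then it spans a mirror.
\end{enumerate}
\end{lemma}

\proof
By convexity, the top cells at $\varrho$ are pairwise opposite in the
link of $\varrho$. Three pairwise opposite vertices have the same type,
which gives~(ii). In~(i), let $e \not\subset R$, and take $q$ in the
interior of $e$ close to $\varrho$. By~\ref{standard}~(i), it has the
same distances to the points of $R$ as a point in the span of $R$.
Hence all triangles with vertex $q$ and base in $R$ are flat,
see~\cite[II.2.9--2.10]{BH}. Now apply~\ref{standard}~(ii) to the convex
cone generated by $R$ and $q$.
\endproof

Let $V$ be the span of a fixed top cell, and $W$ the group generated by
the reflections in its mirrors. For $z$ in the interior of that cell,
$\gr_{z}$ maps $K$ to $V$. On a sheet, this map folds only at panels
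lying in three top cells, hence along mirrors. Unfolding gives an
isometric embedding of the sheet into $V$, unique up to~$W$.
We call it a {\em chart\/} and use it to view the sheet as a polyhedral
cone in $V$. The {\em facets\/} of the sheet are the linear forms
$\beta$, up to positive factors, in its irredundant description by
inequalities $\beta \ge 0$. They are restrictions of roots of $\Delta$.

\begin{definition}
Let the linear form $\alpha$ define a mirror. Two sheets $S$, $S'$
differ by a {\em move across $\alpha$} if $\alpha$ takes both signs on
each of them, and they agree, together with their charts, on
$\{\alpha \ge 0\}$. We say that the move {\em keeps\/} this half.
A facet of $S$ which is not a facet of $S'$ is {\em lost\/} in the move.
\end{definition}

Moves are reversible. The facets of the common half other than $\alpha$
are facets of both sheets. So every lost facet $\beta$ satisfies a
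relation
\begin{equation}\label{loss}
\beta = \sum a_{i} \beta_{i} + t \alpha,
\qquad a_{i} > 0, \quad t > 0,
\end{equation}
where the sum is nonempty and the $\beta_{i}$ are facets of both $S$
and $S'$.

\begin{lemma}\label{connect}
Let a sheet $S$ and a flat $R$ share a top cell. Then a finite sequence
of moves keeping $S \cap R$ leads from $S$ to a sheet containing $R$.
Each $\alpha$ used is negative somewhere on $R$.
\end{lemma}

\proof
If $R \not\subset S$, some top cell $e \subset R$ lies behind a
boundary panel of $S \cap R$. Let $\alpha \ge 0$ be the corresponding
inequality of $S \cap R$. By Lemma~\ref{extend}, the sheet $S$ has
another top cell behind this panel, $\alpha$ defines a mirror, and
$S \cap \{\alpha \ge 0\}$ lies with $e$ in a sheet. This move enlarges
$S \cap R$.
\endproof

In particular, any two sheets through a point $z$ are joined by moves
keeping $z$. If one sheet has no facets, then by~(\ref{loss}) none has
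any, and $\Sigma$ is a subbuilding. In this case we call $K$
{\em complete}.

A point $z \ne 0$ is {\em interior\/} if it is so in every sheet through
it. Then $T_{z}$ is the cone over a building, possibly not thick, whose
Weyl group is the stabilizer $W_{z}$ and whose apartments are the germs
of sheets. It splits off the fixed space $V_{z} \subset V$ of $W_{z}$.
Its chambers are the {\em chambers at $z$}. We use charts giving $z$ a
fixed image, and write $\cF(z)$ for the $W_{z}$-stable set of all
facets of sheets through $z$.

Fix a chamber $c$ at $z$. Every point of $K$ lies in a sheet through
$c$, and when working with such sheets we only use moves keeping $c$.
By Lemma~\ref{connect}, the germ at $z$ can be changed at will by moves
with $\alpha(z)=0$, and sheets with equal germs are joined by moves with
$\alpha(z)>0$. Similarly, let $x \in V$ belong to all sheets through
$c$, so that each sheet determines a {\em lift\/} of $x$ to $K$.

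\begin{lemma}\label{lifts}
Sheets through $c$ with the same lift of $x$ are joined by moves with
$\alpha(x) \ge 0$. From any sheet through $c$, any lift is reached by
moves with $\alpha(x)<0$.

Suppose that some property of sheets changes only in moves with
$\alpha(x)<0$, and only if $\gamma$ is a facet, whereas $\gamma$ is never
lost in such moves. Then the property is constant, or $\gamma$ is a facet
of all sheets through $c$.
\end{lemma}

\proof
The first part is Lemma~\ref{connect}, applied to the second sheet and
to the smallest flat containing $c$ and the lift. Thus the property
depends only on the lift. If it is not constant, we can change it,
starting from any sheet, by moves with $\alpha(x)<0$.
\endproof

\section{Good and bad points}\label{sec3}

We prove by induction on $r$ that $K$ is complete, or that
$\bangle{b,\cdot} \ge 0$ on $K$ for some $0 \ne b \in K$.
From now on we assume this in smaller dimensions, and we assume that
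$K$ is not complete.

\begin{definition}
A point $z \in K$ is {\em good\/} if some $0 \ne b \in T_{z}$ satisfies
$\bangle{b, \gr_{z} y} \ge 0$ for all $y \in K$. Otherwise it is {\em bad}.
\end{definition}

We have to show that $0$ is good. By~\ref{standard}~(i), goodness is an
open condition. If $z \ne 0$ is not interior, the induction hypothesis
applied to the link of its cell gives $0 \ne b \in T_{z}$ with
$\bangle{b,\cdot} \ge 0$ on all of $T_{z}$.
Thus {\em nonzero bad points are interior}.
Moreover, a point in the interior of a sheet has no opposite in $K$,
for otherwise~\ref{standard}~(iii) would give a sheet without facets.

\begin{proposition}\label{reduction}
Suppose that $0$ is bad. Choose a bad $z \ne 0$ with $k := \dim V_{z}$
maximal, and let $\sigma \subset V_{z}$ be the closed face of the mirror
arrangement having $z$ in its relative interior. Then:
\begin{enumerate}
\item $k \ge 3$;
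\item no sheet through $z$ contains a nonzero vector orthogonal
to $\sigma$;
\item all sheets through $z$ contain $\sigma$, the points of
$\sigma \setminus \{0\}$ are bad, and every form in $\cF(z)$ is positive
on $\sigma \setminus \{0\}$.
\end{enumerate}
\end{proposition}

\proof
Let first $z$ be any bad point, and put $V_{0} := 0$. Let $y,y' \in K$,
$y \ne 0$, be such that the projections of $\gr_{z}y$ and $\gr_{z}y'$
to $V_{z}$ add up to zero, but $\gr_{z}y$ and $\gr_{z}y'$ do not point in
opposite directions; we allow $y'=0$. We claim that $z+\eps b$ is bad
for some $b \in T_{z} \setminus V_{z}$.

Let $Q \subset T_{z}$ be defined by $\bangle{b,\gr_{z}y'} \ge 0$ and
$\bangle{b,\gr_{z}w} \ge -1$, where $w$ runs through the vertices of
$\Sigma$. Fix $u$ in the interior of a top cell and a small
$\delta>0$, and consider
$$
\lambda(b) := \bangle{b,\gr_{z}y} + \delta \bangle{b,\gr_{z}u}.
$$
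On each cell of $T_{z}$, maximizing $\lambda$ over $Q$ is a linear
program. Up to isometry only finitely many programs occur, and their
polyhedra are bounded because $z$ is bad. So $\lambda$ attains its
maximum at some $b \in Q$.

Suppose that $z' = z+\eps b$ is good, with vector $b'$. The nonnegative
function $\bangle{b',\gr_{z'}(\cdot)}$ is linear and nonzero on the top
cell of $u$, hence positive at $u$. Moving $b$ in the direction $b'$
then stays in $Q$ and increases $\lambda$, a contradiction.
On $Q \cap V_{z}$ we have $\bangle{\cdot,\gr_{z}y} \le 0$. But this
function is positive at a small multiple of the bisector of
$\gr_{z}y$ and $\gr_{z}y'$, or of $\gr_{z}y$ if $y'=0$, and such a
multiple lies in $Q$. Hence $b \notin V_{z}$ for small $\delta$.
This proves the claim.

For $z=0$ the claim provides a nonzero bad point. For $z$ as in the
statement it shows that no such $y,y'$ exist. Taking $y'=0$ gives~(ii).

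The projections of the sheets through $z$ to $V_{z}$ are finitely many
convex cones. They contain $z$ in their interiors and lie in no common
half-space. If $k \le 2$, the interior of one of them therefore meets the
negative of another in a nonzero point. This gives $y,y'$ with $y$ in
the interior of a sheet. Were $\gr_{z}y$ and $\gr_{z}y'$ of opposite
directions, so would be $y$ and $y'$, which is impossible.
This proves~(i).

Now follow a segment in $\sigma \setminus \{0\}$ starting at $z$, inside
a sheet. Badness is a closed condition. At a bad point in the relative
interior of $\sigma$ we can continue, since the point is interior, and
a small step along $V_{z}$ changes neither the tangent cone nor $\gr$.
So the whole segment consists of bad, hence interior, points.
As $\cF(z) \ne \emptyset$, it follows that $\sigma$ is not a vector
space, and we obtain~(iii).
\endproof

By~(iii), the group $W$ has rank $r$. We may replace $z$ by any point in
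the relative interior of $\sigma$, and we take it generic there.

\section{Criteria for goodness}\label{sec4}

In this section $z$ is an interior point. The first criterion localizes
the method of convex functions used in~\cite{Ke}, \cite{BMR}
and~\cite{RC2}.

\begin{lemma}\label{lowest}
The point $z$ is good in each of the following situations.
\begin{enumerate}
\item Each sheet $S$ through $z$ carries a function $f_{S}$, the minimum
of some of its facets, such that $f_{S} = f_{S'}$ holds near $z$ on every
common chamber.
\item There is a nonempty $W_{z}$-stable subset $\cC \subset \cF(z)$,
with an invariant normalization of its forms, such that the following
holds. For each $\beta \in \cC$ with $\beta(z)$ minimal and each mirror
form $\alpha \notin \RR\beta$ with $\alpha(z) \ge 0$, there is a
{\em test vector\/} $u \in V$ with
$$
\alpha(u) \le 0, \quad \beta(u) = 1, \quad
\gamma(u) \le 1 \text{ for } \gamma \in \cC, \quad
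\gamma(u) \le 0 \text{ for } \gamma \in \cF(z) \setminus \cC.
$$
\end{enumerate}
\end{lemma}

\proof
In~(i) the $f_{S}$ glue to a concave function near $z$. Its differential
$f$ on $T_{z}$ is concave and homogeneous, it is nonnegative on
$\gr_{z}K$, and $f(z)>0$. Let $b$ maximize $f(b) - |b|^{2}/2$.
From $f(b+\eps w) \ge f(b) + \eps f(w)$ we get $f \le \bangle{b,\cdot}$.
So $z$ is good.

In~(ii) let $f_{S}$ be the minimum of the facets of $S$ belonging to
$\cC$. If a minimal $\beta$ is lost, evaluating~(\ref{loss}) at $u$ shows
that the $\beta_{i} \in \cC$ have total weight at least one. Hence, near
$z$ on the kept half, $\beta$ is at least the minimum of these
$\beta_{i}$. So all sheets have a minimal form as a facet, and~(i)
applies.
\endproof

\begin{lemma}\label{apex}
Let $0 \ne x \in V_{z}$.
\begin{enumerate}
\item If $x \in S$ and $-x \in S'$ for sheets $S,S'$ through $z$, then
some sheet with the same germ as $S$ has the image $S + \RR x$ in $V$.
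\item If at most one form of $\cF(z)$ does not vanish at $x$, then $z$
is good.
\end{enumerate}
\end{lemma}

\proof
The lifts $\tilde x \in S$ of $x$ and $y \in S'$ of $-x$ are opposite,
and by~\ref{standard}~(i) the set $P := P(\tilde x,y)$ contains a
neighbourhood of $z$ in $K$. The part of $P$ corresponding to the tangent
cone of $S$ at $\tilde x$ is the sheet required in~(i).

In~(ii), the exceptional form is $W_{z}$-invariant. So we are done if it
is a facet of all sheets through $z$. Otherwise we may assume that all
of them contain $x$, and that one contains a lift $y$ of $-x$.
This $y$ is not interior, so $\bangle{b,\cdot} \ge 0$ on $T_{y}$ for some
$0 \ne b \in T_{y}$. The map $\gr_{y}$ identifies $T_{z}$ with the tangent
cone of $T_{y}$ at $\zeta := \gr_{y}z$. By the proof of~(i), this takes
each $\gr_{z}S$ into $\gr_{\zeta}T_{y}$. Hence $\gr_{\zeta}b$ shows that
$z$ is good.
\endproof

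The next proof uses the Gale duality between bunches of cones and fans,
compare~\cite{BeHa}, and the fact that plane fans are quasiprojective.

\begin{lemma}\label{few}
Let $V_{z} = V$. If the linear relations among the forms of $\cF(z)$
form a space $R$ of dimension at most two, then $z$ is good.
\end{lemma}

\proof
Let $\cF(z) = \{\beta_{1},\ldots,\beta_{n}\}$. Consider the maximal cones
among the images of sheets through $z$. Their duals are cones $D_{I}$
generated by facets $\beta_{i}$, $i \in I$. We need a nonzero form in all
$D_{I}$. By~\ref{apex}~(i), a vector separating $D_{I}$ from $D_{J}$
annihilates both. So their relative interiors meet. Thus we may assume
that there are at least three sets $I$, and also that no index lies in
all of them.

Let $g_{i} \in R^{*}$ be the coordinate functions, and $C_{I}$ the cone
generated by the $g_{i}$ with $i \notin I$. Some relation is positive on
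$I \setminus J$, negative on $J \setminus I$ and zero outside $I \cup J$.
Hence $C_{I} \cap C_{J}$ is a proper face of both cones. As there are
three of them in a plane, they are pointed. Let $\mu$ be the gauge of
the convex hull of $0$ and the unit vectors on their extreme rays.
For each $I$, some $\lambda_{I} \in R$ agrees with $\mu$ on $C_{I}$ and is
smaller on all other extreme rays. Then
$\sum \mu(g_{i})\beta_{i} = \sum (\mu - \lambda_{I})(g_{i})\beta_{i}$
is nonzero and lies in every $D_{I}$.
\endproof

Now let $\dim V_{z} = r-1$. We call the chambers at $z$ {\em pages}; each
sheet through $z$ has two. Let $h$ define $V_{z}$, and use charts with
$h \ge 0$ on the page $p$ under consideration. Then $h$ gives a function
$h_{p}$ on $K$, equal to $|h|$ over $p$ and to $-|h|$ over the other
pages. Let $\ell$ denote a $W_{z}$-invariant form. A nonzero form
$\ell + \lambda h$ is {\em common\/} for $p$ if it is nonnegative on all
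sheets through $p$, i.e.~if $\ell + \lambda h_{p} \ge 0$ on $K$.

\begin{remark}\label{sharing}
Suppose that $\ell \notin \cF(z)$ spans an extreme ray of the cone
generated by the restrictions of $\cF(z)$ to $V_{z}$. Say that a sheet
{\em falls\/} on its page $p$ if it has a facet $\ell + \lambda h$ with
$\lambda<0$. By~(\ref{loss}), a move across $h$ preserves the least
$\lambda$ among such facets of either sign. So it does not change whether
the sheet falls on the kept page. If the sheet does not fall there, the
move does not change whether it falls on its second page either.
\end{remark}

\begin{lemma}\label{pages}
The point $z$ is good in each of the following situations.
\begin{enumerate}
\item Some page has a common form with $\lambda \ge 0$.
\item One form is common for all pages but at most one.
\item There are two forms such that one of them is common for each page.
\item A form $\ell-h \in \cF(z)$ is never lost in a move keeping the page,
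and $\ell+h$ is lost across $h$ only from sheets on which $\ell \ge 0$.
\item In the setting of~\ref{sharing}, some sheet falls. One form is
common for each page on which all sheets fall, and another one for each
page on which some but not all sheets fall.
\end{enumerate}
\end{lemma}

\proof
Case~(i) is the definition, so in~(ii) and~(iii) we may take
$\lambda=-1$. If $\ell-h$ is common for all $p \ne q$, then
$\ell + h_{q} \ge 0$. If the forms in~(iii) are $\ell-h$ and $\ell'-h$,
and~(ii) does not apply, then $\ell+\ell' \ge 0$.

In~(iv), the form $\ell-h$ is a facet of all sheets through some page $p$.
By~(ii) we may assume that for two pages it is a facet of no sheet.
Clearly $\ell \ge 0$ over $p$. Let $y \in K$ lie over $q \ne p$, and take
a sheet through $y$ and $p$. Seen from $q$, it has the facet $\ell+h$.
This is lost on replacing $p$ by one of the two pages, different
from~$q$. Thus $\ell \ge 0$ on $K$.

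In~(v), apply~(iii) if every page has a falling sheet. If one page has
none, all other pages behave alike by~\ref{sharing}, and~(ii) applies.
\endproof

\section{Signed permutations}\label{sec5}

Here we suppose that $W$ acts by signed permutations on an orthogonal
basis $e_{1},\ldots,e_{r}$ of $V$, with coordinates $x_{1},\ldots,x_{r}$.
Fix $1 \le m<r$, and let $i,j \le m < n$ throughout. The forms $x_{i}$ and
$x_{i} \pm x_{n}$ are called {\em thin at $i$}.

\begin{proposition}\label{polar}
Let $a = e_{1}+\ldots+e_{m}$ be a bad point. Suppose that every
$\beta \in \cF(a)$ which is not thin satisfies, for all $i \ne j$ and $n$,
$$
\beta(a-e_{i}) > 0, \qquad
\beta\bigl(a - \tfrac{1}{2}(e_{i}+e_{j}) \pm e_{n}\bigr) \ge 0.
$$
Then $\cF(a)$ contains no form $x_{i} \pm x_{n}$.
\end{proposition}

\proof
The cone $T_{a}$ is a product of two factors, modelled on the first $m$
and the last $r-m$ coordinates. The points of the first factor with
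coordinates $0,-1$ are the subspaces $Z$ of a generalized projective
space, with {\em atoms\/} $f=-e_{i}$. The points of the second factor with
coordinates $0,\pm 1$ are the singular subspaces $Y$ of a generalized
polar space, with {\em points\/} $p = \pm e_{n}$; we write
$x_{p} := \pm x_{n}$. As dimension we take the squared norm. Then
$$
\bangle{Z,Z'} = \dim (Z \cap Z'), \qquad
\bangle{Y,Y'} = \dim (Y \cap Y') - \dim (Y/Y \cap Y'^{\perp}).
$$
A move keeping $a$ and the direction $f=-e_{i}$ has
$\alpha(a-e_{i}) \ge 0$. So if it loses a form thin at $i$, then
$\alpha(a-e_{i})=0$, and all facets in~(\ref{loss}) are thin at~$i$.

{\em Step 1.}
Write $f \sim p$ if a sheet whose germ contains $f$ and $p$ has the facet
$x_{i}-x_{p}$. This does not depend on the sheet. Indeed, if this facet
were lost in a move keeping $f$ and $p$, then at $e_{i}+p$ the left side
of~(\ref{loss}) would vanish and the right side would be positive.

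For fixed $p$, the atoms $f \not\sim p$ form a subspace. To see this, take
a sheet whose germ contains $p$ and two such atoms $-e_{i}$, $-e_{j}$.
By hypothesis it contains $a - \frac{1}{2}(e_{i}+e_{j}) + p$. A move across
$x_{j}-x_{i}$ keeps this point and replaces $-e_{j}$ by any third atom on
the line. So $x_{j}-x_{p}$ is no facet of the new sheet.
We write $Q(Y)$ for the subspace of atoms with $f \not\sim p$ for all
$p \in Y$.

{\em Step 2.}
Call $f$ {\em free\/} if in some sheet the facets thin at $i$ are the
$x_{i}+x_{q}$, where $q$ runs through the coordinate points of a singular
subspace $t(f)$, possibly zero. Choose $t(f)$ minimal. Consider moves
keeping $f$ and $t(f)$. By~(\ref{loss}), a new facet thin at $i$ would be
nonnegative at $f+t(f)$, hence one of the old ones. By minimality none is
lost. Such moves bring any point $p$ into the germ. Therefore
$$
f \not\sim p \iff p \perp t(f).
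$$
Call $Z$ {\em free\/} if its atoms are free and their $t(f)$ span a
singular subspace $t(Z)$.

For $y \in K$ and $s>0$, let $Z_{s}$ and $Z'_{s}$ be spanned by the
$-e_{i}$ with $x_{i}(y) \le -s$ and $x_{i}(y)<s$ respectively, and $Y_{s}$
by the $p$ with $x_{p}(y) \ge s$. Inside one chamber we have
\begin{equation}\label{layers}
\gr_{a}y = \int_{0}^{\infty} \bigl(Z_{s} + (a+Z'_{s}) + Y_{s}\bigr)\, ds.
\end{equation}
Using a sheet through $y$ whose germ contains given $f$ and $p$, we see
that $Z'_{s} \subset Q(Y_{s})$. Likewise, each atom $f$ of $Z_{s}$ is free,
and $t(f)$ is orthogonal to every point orthogonal to $Y_{s}$.
So $Z_{s}$ is free and $t(Z_{s}) \subset Y_{s}$.

{\em Step 3.}
Each free $Z$ has a Harder--Narasimhan chain
$0 = Z^{0} \subset Z^{1} \subset \ldots \subset Z$. Here $Z^{l}$ is chosen
to minimize the slope
$\dim (t(Z^{l})/t(Z^{l-1}))/\dim (Z^{l}/Z^{l-1})$, so that the slopes
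do not decrease. Let $L(s)$ be the sum of all terms of slope at most $s$
in these chains, and $L$ the sum of all free atoms.
By~(\ref{layers}) we have $\bangle{a+L,\gr_{a}y} \ge 0$ on $K$. Since $a$
is bad, $L$ is the whole space. Thus we may define
$$
g := \int_{0}^{\infty} (a+L(s))\, ds.
$$
For free $Z$, comparison with its own chain gives
\begin{equation}\label{first}
\bangle{g,Z} = -\int_{0}^{\infty} \dim (Z/Z \cap L(s))\, ds
\ge -\dim t(Z).
\end{equation}
Let $N$ be the set of points orthogonal to all $t(f)$. For
$Z' \subset Q(Y)$ we claim
\begin{equation}\label{second}
\bangle{g,a+Z'} = \int_{0}^{\infty} \codim (Z'+L(s))\, ds
\ge \dim (Y/Y \cap N).
\end{equation}
Take finitely many chains whose terms generate all $L(s)$. List their
terms as $U_{1},U_{2},\ldots$ with slopes $s_{1} \le s_{2} \le \ldots$,
respecting each chain. Put
$$
X_{l} := Z'+U_{1}+\ldots+U_{l}, \qquad
Y^{l} := Y \cap t(U_{1})^{\perp} \cap \ldots \cap t(U_{l})^{\perp}.
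$$
By Step~1 we have $X_{l} \subset Q(Y^{l})$. In particular, the last $Y^{l}$
is $Y \cap N$. The subspace $U' := U_{l} \cap X_{l-1}$ contains the
predecessor of $U_{l}$ in its chain, and $t(U') \perp Y^{l-1}$. Hence
$$
\dim (Y^{l-1}/Y^{l}) \le \dim (t(U_{l})/t(U'))
\le s_{l} \dim (U_{l}/U') = s_{l} \dim (X_{l}/X_{l-1}).
$$
Summing over $l$ gives~(\ref{second}).

{\em Step 4.}
Let $M$ be the singular subspace spanned by all $t(Z) \cap N$.
Then $M^{\perp}$ contains $N$ and all $t(Z)$. For $t(Z) \subset Y$ this
implies
$$
\bangle{M,Y} + \dim (Y/Y \cap N)
= \dim (Y \cap M) + \dim (Y \cap M^{\perp}/Y \cap N) \ge \dim t(Z).
$$
Together with~(\ref{layers}), (\ref{first}) and~(\ref{second}), we obtain
$\bangle{g+M,\gr_{a}y} \ge 0$ on $K$. Since $a$ is bad, $g=0$. So the free
atoms with $t(f)=0$ span the whole space. By Step~1, the relation
$f \sim p$ never holds.
\endproof

\section{Proof of the results}\label{sec6}

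The {\em cotype\/} of $\Sigma$ is the type of the link of a top cell in
$\Delta$. We need the following data on $V$ for $\Delta$ of type $F_{4}$ or
$E_{n}$, assuming that $W$ has rank $r$. The groups $W$ are those
determined by Howlett~\cite{Ho}.

For $r=3$, the group $W$ is reducible or of type $B_{3}$, and the roots of
$\Delta$ define at most $19$ planes in $V$, see~\cite[App.~C]{OT}.
For $r \ge 4$, the possibilities are listed below. The last column
describes the restricted roots up to scalars, omitting the roots of $W$.
A {\em spin form\/} $s$ is a form $\sum \pm x_{i}$ involving all $x_{i}$,
and $v$ is the coordinate of a factor $A_{1}$.
$$
\begin{array}{llll}
& \text{type: cotype} & W & \text{further forms} \\ \hline
1 & E_{n}: \emptyset,\ A_{1},\ A_{2} & \text{roots lying in } V
  & \text{see Case 1} \\
2 & E_{8}: 2A_{2} & G_{2} \times G_{2}
  & \text{short root} + \text{short root} \\
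3 & E_{8}: 2A_{1},\ A_{3} & B_{6},\ B_{5} & s \\
4 & E_{8}: A_{2}+A_{1},\ A_{4} & A_{5},\ A_{4} & \text{minuscule weights} \\
5 & E_{8}: 4A_{1} & B_{4} & \pm x_{i} \pm x_{j} \pm x_{l} \\
6 & F_{4}: \emptyset;\ E_{7}: (3A_{1})'';\ E_{8}: D_{4} & F_{4} & \text{none} \\
7 & E_{7}: 2A_{1},\ A_{3} & B_{4} \times A_{1},\ B_{3} \times A_{1}
  & s/2 \pm v \\
  & E_{7}: (3A_{1})';\ E_{8}: 3A_{1} & C_{3} \times A_{1},\ F_{4} \times A_{1}
  & \text{short root} \pm v \\
  & E_{8}: A_{3}+A_{1} & B_{3} \times A_{1} & s,\ x_{i} \pm v,\ s/2 \pm v \\
8 & E_{8}: A_{2}+2A_{1} & B_{3} \times A_{1}
  & x_{i} \pm v,\ s \pm v,\ s/3 \pm v
\end{array}
$$
The two remaining cotypes, $2A_{1}$ in $E_{6}$ and $A_{2}+A_{1}$ in $E_{7}$,
have $r=4$ and $W$ of rank three.

For row~2, project the roots of $E_{8}$ to two factors of a subsystem
$4A_{2}$. In row~4, all other roots pair with the roots in $V$ to
$0,\pm 1$. For the other rows, evaluate the standard roots
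$\pm\epsilon_{i} \pm \epsilon_{j}$ and $\frac{1}{2}\sum \pm\epsilon_{i}$
of $E_{8}$ at
\begin{gather*}
(x_{1},\ldots,x_{r},0,\ldots,0), \quad
(x_{1}+x_{2},x_{1}-x_{2},x_{3},x_{3},x_{4},x_{4},0,0), \\
(x_{1},\ldots,x_{4},v,v,0,0), \quad (x_{1},x_{2},x_{3},v,v,0,0,0), \quad
(x_{1},x_{2},x_{3},v,v,v,0,0),
\end{gather*}
and the roots of $E_{7} = (\epsilon_{7}-\epsilon_{8})^{\perp}$ at
\begin{gather*}
(x_{1},x_{1},x_{2},x_{2},x_{3},x_{3},x_{4},x_{4}), \quad
(x_{1},\ldots,x_{4},0,0,v,v), \\
(x_{1},x_{2},x_{3},0,0,0,v,v), \quad
(x_{1}+x_{2},x_{1}-x_{2},v,v,0,0,x_{3},x_{3}).
\end{gather*}

\proof[Proof of Theorem~\ref{main}]
Suppose that $0$ is bad, and take $z$ and $\sigma$ as in
Proposition~\ref{reduction}. Write $\cF := \cF(z)$. We show that $z$, or
another nonzero point of $\sigma$, is good, which is a contradiction.

By~\ref{reduction}~(ii) and~(iii), the space $V$ lies in one irreducible
factor of $\Delta$. So let $\Delta$ be irreducible. Whenever $W$ acts by
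signed permutations, we number the coordinates such that
$z_{1} = \ldots = z_{m} > z_{m+1} \ge \ldots \ge z_{r} \ge 0$.
Then $a := e_{1}+\ldots+e_{m}$ lies in $\sigma$, and $k \ge 3$ implies
$m \le r-2$.

\smallskip
{\em Classical types.}
In type $A_{n}$ all forms are differences of coordinates.
Apply~\ref{lowest}~(ii) with $\cC=\cF$ and test vectors having
coordinates $0,1$. In types $B_{n}$ and $D_{n}$,
Proposition~\ref{polar} shows that all forms of $\cF$ vanish at
$z-z_{1}a$. So~\ref{apex}~(ii) applies.

\smallskip
{\em Exceptional types with $r=3$.}
Here $\sigma$ is a chamber of $W$. If $W = I_{2}(l) \times A_{1}$, there
are at most $18-l$ forms $b+v$ with $b \ne 0$. Each $b$ is positive on at
most $l-1$ of the $2l$ closed sectors of $I_{2}(l)$. Averaging gives
$|\cF| \le (l-1)(18-l)/2l < 6$. If $W=B_{3}$, there is room only for the
four spin planes besides the nine mirrors. Then $\cF$ is contained in
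$\{x_{1}, x_{1}+x_{2}, x_{1}+x_{3}, x_{1}+x_{2} \pm x_{3}\}$.
In both cases apply~\ref{few}, or~\ref{apex}~(ii) if $\cF$ does not span.

\smallskip
{\em Case 1.}
A restricted root is a root, of squared length $2$, or has squared length
$\mu=3/2$ for cotype $A_{1}$ and $\mu=4/3$ for cotype $A_{2}$. Distinct
restricted roots have inner product at most $1$. If both are of the second
kind, it is at most $2/3$, as one sees by choosing preimages whose
components orthogonal to $V$ have inner product at least $1/3$.
Multiply those of the second kind by $3/2$, take $\cC=\cF$, and take $u$
proportional to $\beta + s_{\alpha}\beta$.

To check this, write $\beta$ for the unscaled vector, and let
$\bangle{\beta,\alpha} = \pm 1$. If $\beta$ is a root, it has the value
$3$ at $\beta + s_{\alpha}\beta$, and no scaled form has a larger one.
Otherwise its scaled form has the value $\frac{3}{2}(2\mu-1) > 2$, as does
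that of $s_{\alpha}\beta$, and all others have value at most $2$.
The case $\bangle{\beta,\alpha}=0$ is immediate.

\smallskip
{\em Case 2.}
As $\sigma$ meets both factors, all forms of $\cF$ are sums of short roots
from the two factors. Take $\cC=\cF$, and $u$ proportional to the summand
of $\beta$ in the factor not containing $\alpha$.

\smallskip
{\em Case 3.}
We first apply~\ref{lowest}~(ii) at the point $a$, with
$\beta = \sum \eta_{i}x_{i}$, $\eta_{i} = \pm 1$.
If $m=1$, let $\cC$ consist of all spin forms of $\cF(a)$, and take
$u = \eta_{n}e_{n} + \eta_{n'}e_{n'} - e_{1}$ with two indices $n,n'>1$ not
occurring in $\alpha$.
If $m=3$, let $\cC$ consist of those having some $\eta_{i}=-1$ with
$i \le m$. Take $u=-e_{i}$, except for $\alpha = x_{j}-x_{i}$ with
$j \le m$, where we take $u = (\sum_{n>3}\eta_{n}e_{n} - a)/(r-4)$.
As $a$ is bad, both sets $\cC$ are empty. Now the hypothesis
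of~\ref{polar} holds for every $m \le 4$. So the only forms of $\cF$
involving some $x_{n}$, $n>m$, are spin forms.

If there are none, use~\ref{apex}~(ii). Otherwise take them for $\cC$ at
$z$. Then $\eta_{n}e_{n}$ with a suitable $n>m$, or $-e_{i}$ with
$i \le m$ and $\eta_{i}=-1$, is a test vector, unless $m=r-2$ and
$\beta = x_{1}+\ldots+x_{r-1} \pm x_{r}$. These two spin forms have the
largest values at $z$. So if one of them is minimal, no others occur,
and~\ref{apex}~(ii) applies with $x = e_{r-1}+e_{r}$.

\smallskip
{\em Case 4.}
Let $V = \{x \in \RR^{n}; \; \sum x_{i}=0\}$, $n \le 6$, and
$x_{I} := \sum_{i \in I}x_{i}$. The face $\sigma$ cuts $[n]$ into at least
four consecutive blocks. Call a form {\em monotone\/} if no coefficient
exceeds one in an earlier block. The roots in $\cF$ are monotone.
If $x_{I} \in \cF$, then $|I \cap [l]| > l\,|I|/n$ holds at each cut $l$.
For $|I|=2$ this says $I \subset [l]$ if $l \ge 3$, and
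$I \cap [l] \ne \emptyset$ otherwise. For $|I|=3$ and $n=6$ it says
$[l] \subset I$ if $l \le 2$, $|I \cap [3]| \ge 2$ if $l=3$, and
$I \subset [l]$ if $l \ge 4$. The other sizes are trivial or follow by
taking complements. Hence $x_{I}$ is monotone, or $I$ arises from some
$[l]$ by replacing an element $i$ of the block $B$ before the cut $l$ by
an element $j$ of the block $B'$ after it.

Let $\cC$ consist of the forms of the latter kind. Then $u=e_{j}-e_{i}$
is a test vector, unless $\alpha = x_{j}-x_{w}$ or $\alpha = x_{w}-x_{i}$.
In the first case take $\sum_{j' \in B'}(e_{j'}-e_{i})$ if $w \in B'$, and
$e_{j}+e_{w}-2e_{i}$ otherwise. The second case is symmetric.
So all forms of $\cF$ are monotone.

Consider the blocks other than the first and the last. If one is a pair
$\{i,j\}$, just two forms can be nonzero at $e_{i}-e_{j}$.
By~\ref{reduction}~(ii) both are facets of all sheets, and their
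$W_{z}$-invariant sum shows that $z$ is good. If two adjacent ones are
singletons $\{i\}$ and $\{j\}$, use~\ref{apex}~(ii) with $e_{i}-e_{j}$.

Up to symmetry, the block sizes $1,3,1,1$ remain. By monotonicity,
$x_{[5]}$ is lost only across $x_{5}-x_{6}$ and only if $x_{[4]}$ is a
facet, and $x_{[4]}$ is not lost in such moves. Apply~\ref{lifts} to a
point just behind the corresponding wall of $\sigma$. If
$x_{[5]} \in \cF$, then $x_{[4]}$ or $x_{[5]}$ is nonnegative on $K$.
Otherwise use~\ref{apex}~(ii) with $e_{5}-e_{6}$.

\smallskip
{\em Case 5.}
Let $m=1$. The forms of $\cF$ are $x_{1}+b$, where $b$ is zero or a root
of $B_{3}$ with $b(z) \ge 0$. If a move with $\alpha = x_{1}+b'$ loses
$x_{1}+b$, then $b$ is a convex combination of $b'$ and points of the cube
$[-1,1]^{3}$. Here $b' \ne b$ has at most one nonzero entry, which forces
$b=0$. So the facets with $b \ne 0$ depend only on the germ at $a$.

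If some such facet has $b(z)=0$, then $b=\pm h$, and~\ref{pages}~(iv)
applies with $\ell=x_{1}$. Otherwise, evaluating~(\ref{loss}) at
$z-z_{1}a$ shows that moves with $\alpha(a)=0$ never lose $x_{1}$. Some
sheet lacks the facet $x_{1}$, since $z$ is bad. Such moves lead from it
to all germs at $a$ of sheets through $z$. Along the way, (\ref{loss})
involves only facets with $b \ne 0$, of total weight one. So the minimum
of these facets satisfies~\ref{lowest}~(i).

Let $m=2$, so $h=x_{1}-x_{2}$. The forms of $\cF$ are among
$x_{1}+x_{2}+b'$ with $b' \in \{0,\pm x_{3},\pm x_{4}\}$, and $x_{1}+b$,
$x_{2}+b$ with $b \in \{0,x_{4},x_{3}-x_{4},x_{3},x_{3}+x_{4}\}$.
Choose $z_{3}>2z_{4}$, so that the last list increases at $z$.
If only $b=0$ occurs, $x_{2}$ is common for all pages
by~\ref{reduction}~(ii). Otherwise let $b \ne 0$ be the first one that
occurs. Fix a page. By evaluation at $e_{1}$, the loss of a facet not
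involving $x_{1}$ involves only such facets. So the argument for $m=1$
shows that $x_{2}$ is common, or that $x_{2}+b$ is a facet of all or of no
sheets through the page. Now~\ref{pages}~(v) applies with
$\ell = \frac{1}{2}(x_{1}+x_{2})+b$.

\smallskip
{\em Case 6.}
Take the simple forms $x_{2}-x_{3}$, $x_{3}-x_{4}$, $x_{4}$ and
$\delta := x_{1}-x_{2}-x_{3}-x_{4}$, with opposite vertices
$$
w_{1}=(1,1,0,0), \quad w_{2}=(2,1,1,0), \quad w_{3}=(3,1,1,1), \quad
w_{4}=(1,0,0,0).
$$
By the symmetry of the Coxeter graph we may assume
$w_{2},w_{4} \in \sigma$. We denote $x_{1}+b \in \cF$ by $b$. This is $0$,
a face centre $\pm e_{2},\pm e_{3},\pm e_{4}$, or a corner of the cube
$[-1,1]^{3}$ other than $({-}{-}{\pm})$. If $\alpha(w_{4})=0$,
then~(\ref{loss}) says that $b-t\alpha$ is a convex combination of
facets. If $\alpha = x_{1}+b'$, it says that $b$ is a convex combination
of $b'$ and facets. In particular, the latter moves lose no corner.

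Put $\beta := -e_{3}$ and $\gamma_{\pm} := ({+}{-}{\pm})$ if
$w_{1} \in \sigma$, and $\beta := -e_{2}$ and
$\gamma_{\pm} := ({-}{+}{\pm})$ otherwise. Fix a chamber $c$ at $z$.
The face of the cube with centre $\beta$ contains no further points of
$\cF$ than $\gamma_{\pm}$. It follows that $\beta$ is lost only across
$\delta$, with $\gamma_{+}$ a facet, or across $\delta+2x_{4}$, with
$\gamma_{-}$ a facet. These two are the positive mirror forms that are
negative at $x=(1,1,1,0)$, and $x$ lies in all sheets.
By~\ref{lifts}, the presence of $\beta$ depends only on the lift of $x$,
and we can change the lift without changing the corners.

Call the direction in which a sheet leaves the edge $w_{2}w_{3}$ towards
$\delta<0$ its {\em leg}. We obtain:
\begin{itemize}
\item[(a)] If $\gamma_{-}$ is not common for $c$, the presence of $\beta$
depends only on the leg.
\item[(b)] If all sheets through $c$ with a certain leg have the facet
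$\beta$, then $\beta$ or $\gamma_{+}$ is common for $c$.
\end{itemize}
For~(a), start from a sheet without $\gamma_{-}$; by~\ref{connect}, two
lifts with the same leg are joined without crossing $\delta$.
For~(b), pass from any sheet to a lift without $\beta$, and then move
across $\delta$ to the given leg. In particular, if $\beta$ occurs in a
sheet through $c$, then one of $\beta$, $\gamma_{\pm}$ is common.

Suppose that $w_{1} \in \sigma$. Then $\cF$ is contained in the five pairs
$$
-e_{3},({+}{-}{-}); \quad -e_{4},({+}{-}{+}); \quad e_{4},({+}{+}{-});
\quad e_{3},({+}{+}{+}); \quad e_{2},0,
$$
and the symmetry of the Coxeter graph swaps the members of each pair.
Thus, if a member of the first pair occurs for $c$, a member of the first
two pairs is common. If none occurs, $-e_{4}$ is lost only across $\delta$
and with $({+}{+}{-})$ a facet. By~\ref{lifts}, if $-e_{4}$ then occurs,
$-e_{4}$ or $({+}{+}{-})$ is common. Symmetrically, if $({+}{-}{+})$
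occurs, $({+}{-}{+})$ or $e_{4}$ is common.
For $k=4$ this leaves six forms spanning $V^{*}$, and~\ref{few} applies.

For $k=3$ we have $h=x_{4}$. If one of $-e_{3}$, $({+}{-}{\pm})$ occurs,
then one occurs for every page, since these are the facets vanishing at
$(1,0,1,0)$ and moves across $h$ keep this point. So~\ref{pages}~(i)
applies, or each page has $({+}{-}{-})$ or $-e_{4}$ as a common form.
If none occurs, each page has $-e_{4}$ or $({+}{+}{-})$ as a common form,
by the above and~\ref{reduction}~(ii). Apply~\ref{pages}~(iii).

Suppose that $w_{1} \notin \sigma$, so $h=x_{2}-x_{3}$, and let first
$\beta \in \cF$. Moves across $h$ keep the lift of $x$ and the leg.
By~\ref{sharing}, for a given lift $\beta$ is present for no page or for
all but at most one. If it never occurs for some page, all other pages
behave alike. Then~(a) and~(b) show that one of $\beta$, $\gamma_{\pm}$ is
common for all of them, and~\ref{pages}~(ii) applies.

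So let $\beta$ occur for every page. If for some lift it is present for no
page, each page has $\gamma_{+}$ or $\gamma_{-}$ as a common form.
Otherwise, either each page has $\beta$ or $\gamma_{-}$ as a common form,
or by~(a) there are a page and a leg for which $\beta$ is always absent.
With this leg, $\beta$ is present for all other pages. So by~(b) each page
has $\beta$ or $\gamma_{+}$ as a common form. In all three situations
\ref{pages}~(iii) applies.

Let now $\beta \notin \cF$. Then $\gamma_{-}$ is never lost in a move
keeping the page, and its mirror image $({+}{-}{-})$ is lost across $h$
only if $-e_{4}$ or $\gamma_{-}$ is a facet. So~\ref{pages}~(iv) gives
$\gamma_{-} \notin \cF$, and then in the same way $\gamma_{+} \notin \cF$.
The only remaining form with negative coefficient of $h$ is $e_{3}$.
By~\ref{reduction}~(ii) it is common for all pages.

\smallskip
{\em Case 7.}
Write the mixed forms as $\omega \pm v$. Each $\omega$ lies on the boundary
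of the convex hull of all of them. If $v(z)>0$, all forms of $\cF$ are of
the shape $\omega+v$. Take $\cC=\cF$. For $\alpha=v$ a supporting
hyperplane at $\omega$ gives a test vector, and for other $\alpha$ the
vector dual to $v$ is one.

Let $v(z)=0$. Then $T_{z}$ has a factor with coordinate $v$, whose
chambers we call {\em legs\/} $j$, with functions $v_{j}$ on $K$. There is
at most one further factor, with pages $p$ and coordinate $h$.
By~\ref{reduction}~(ii), each sheet has a facet $\omega-v$. Consider the
$\omega$ with $\omega-v \in \cF$ and $\omega(z)$ minimal. They are a single
invariant form $\ell$ or a pair $\ell \pm h$. Let $\omega_{0}$ be $\ell$ or
$\ell-h$ accordingly. Compare the coefficients of $v$ in~(\ref{loss}), and
then the values near $z$. This shows that $\omega_{0}-v$ is never lost in
a move keeping a chamber at $z$. It also shows that $\ell+h-v$ is lost
across $h$ only if $\ell-h-v$ is a facet. Let $J_{p}$ be the set of legs for
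which $\omega_{0}-v$ is present, given the page $p$. A leg lying in some
$J_{p}$ thus lies in all but at most one.

Suppose that every leg lies in some $J_{p}$. If $\omega_{0}=\ell$, then
$\ell \ge 0$ on $K$. In the other case, if some $J_{q}$ is empty, then
$\ell+h_{q} \ge 0$ on $K$. If none is empty, consider a point over $(p,j)$.
There $\ell \ge |h|+|v|$ if $j \in J_{p}$, and $\ell \ge \pm(|h|-|v|)$
otherwise. So again $\ell \ge 0$ on $K$.

Suppose that a leg $j$ lies in no $J_{p}$. Then some mixed form is larger
at $z$ than $\omega_{0}$. We claim that $\omega_{0}+v$ is lost across $v$
only from sheets with $\omega_{0} \ge 0$. This is clear if some face of the
cone generated by the restrictions of $\cF$ to $\{v=0\}$ contains
$\omega_{0}$ and no other $\omega$. Such a face exists:
\begin{itemize}
\item For $B_{3}$ and $C_{3}$, the face $\sigma$ is a chamber of this
factor, and all $\omega$ are extreme.
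\item For $B_{4}$ and $F_{4}$ with $e_{1} \in \sigma$, the spin forms are
corners of a cube as in Case~6. The only other $\omega$ is $x_{1}$, the
largest one for $F_{4}$.
\item For $B_{4}$ with $e_{1} \notin \sigma$, we have
$\omega = \frac{1}{2}(x_{1}+x_{2} \pm x_{3} \pm x_{4})$. On $V_{z}$ these
give the points $(\pm\frac{1}{2},\pm\frac{1}{2})$, and the roots give
$(0,0),(1,0),(0,1)$. All $\omega$ but the largest are extreme.
\item For $F_{4}$ with $e_{1} \notin \sigma$, the roots positive on
$\sigma$ restrict to multiples of $111$, $112$, $122$, $123$, $124$, $134$,
$234$ in terms of simple roots. The short ones give the first four, and
the first three of these are extreme. Over $111$ lies just a pair
$\ell \pm h$, and over $112$ and $122$ lies just one short root each.
\end{itemize}
The proof of~\ref{pages}~(iv), applied to the sheets through a page $p$
with $J_{p} \ne \emptyset$, now gives $\omega_{0}+v_{j} \ge 0$ if $J_{p}$
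misses only $j$, and $\omega_{0} \ge 0$ otherwise. For $\omega_{0}=\ell$ we
are done. For $\omega_{0}=\ell-h$, argue as in~\ref{pages}~(iii) with $\ell$
and $\ell+v_{j}$ if no $J_{p}$ is empty. If one is empty, the others
coincide, and we argue as in~\ref{pages}~(ii).

\smallskip
{\em Case 8.}
Let $v(z)>0$. If $\sigma$ contains $e_{1}$ and $e_{1}+e_{2}$,
use~\ref{apex}~(ii) with $e_{1}-e_{2}$. If $e_{1} \notin \sigma$, then
by~\ref{reduction}~(ii) all sheets have the facets $x_{1}+v$ and $x_{2}+v$,
whose sum is invariant. If $e_{1}+e_{2} \notin \sigma$, then
$h=x_{2}-x_{3}$. The forms with negative coefficient of $h$ are $s+v$ and
$s/3+v$ with $s = x_{1}-x_{2}+x_{3}$. All of $\cF$ is nonnegative at
$e_{1}-e_{3}$ and $e_{2}+e_{3}$, and only these two forms vanish at both.
So~(\ref{loss}) shows that $s+v$ is never lost in a move keeping the page.
By~\ref{reduction}~(ii), one of the two is common for each page.

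Let $v(z)=0$, so $h=v$. The restrictions of $\cF$ to $V_{z}$ lie on the
rays of $x_{1}$, $x_{1}+x_{2}$, $x_{1}+x_{3}$ and
$s_{\pm} := x_{1}+x_{2} \pm x_{3}$. If neither $s_{+}$ nor $s_{-}$ occurs,
$x_{1}-v$ is common for all pages. Otherwise let $s := s_{-}$ if this ray
occurs, and $s := s_{+}$ if not. We use~\ref{pages}~(v) with $\ell=s$.

As in Case~7, the form $s/3-v$ is never lost in a move keeping the page.
If it is the only facet over $s$ in some sheet, then by~\ref{sharing} it
is common for all pages but one. Excluding this, $s-v$ is nonnegative on
every falling sheet.

If a move changes whether a sheet falls, it loses $s-v$, and~(\ref{loss})
involves a facet with negative coefficient of $v$ that does not lie over
$s$. For $s=s_{-}$, evaluation at $e_{1}-e_{2}$ and $e_{2}+e_{3}$ shows that
$\alpha = x_{2}-x_{3}$ and that this facet is $x_{1}-v$. By evaluation at
$e_{2}$, such moves do not lose $x_{1}-v$. For $s=s_{+}$, the facet is again
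$x_{1}-v$, and evaluation at $e_{2}$ and $e_{3}$ shows that it is never
lost. Using~\ref{lifts} in the first case, we see that $x_{1}-v$ is common
for each page on which some but not all sheets fall.
This completes the last case.
\endproof

\proof[Proof of Corollary~\ref{centre}]
A complete CAT(1) space of finite dimension and circumradius at most
$\pi/2$ has a circumcentre fixed by all its isometries,
see~\cite[Prop.~1.4]{BL}. By Theorem~\ref{main}, this applies to $\Sigma$.
\endproof

\end{document}
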